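\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=3cm]{geometry}
\usepackage[shortlabels]{enumitem}

\newcommand{\bk}{\mathbf{k}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Proj}{\mathbb{P}}
\newcommand{\Vscr}{\mathscr{V}}
\newcommand{\Tscr}{\mathscr{T}}
\newcommand{\q}{\mathfrak{q}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\SAut}{SAut}
\DeclareMathOperator{\lnd}{LND}
\DeclareMathOperator{\klnd}{KLND}
\DeclareMathOperator{\DJL}{DJL}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ML}{ML}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Div}{div}

\swapnumbers
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\newtheorem*{corollaryD}{Corollary D}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
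\newtheorem{definition}[subsection]{Definition}
\newtheorem{notation}[subsection]{Notation}
\newtheorem{example}[subsection]{Example}
\newtheorem{noname}[subsection]{}

\title[Generation and conjugacy for Borel subgroups]{Generation and conjugacy for Borel subgroups\\ of automorphism groups of affine varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an affine variety over an algebraically closed field $\bk$ of characteristic zero, and suppose that some Borel subgroup of $\Aut(X)$ has a non-commutative unipotent radical. We prove that, unless $X$ is the affine plane, the connected group $\Aut^\circ(X)$ maps onto a free group of rank $|\bk|$ by a homomorphism that is trivial on every Borel subgroup and on every algebraic subgroup. We also prove that the automorphism group of an affine variety has $|\bk|$ conjugacy classes of Borel subgroups as soon as two nontrivial $\G_a$-actions with different rings of invariants share a nonconstant invariant. The first proof rests on a degree inequality obtained from inversion of adjunction.
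\end{abstract}

\maketitle

\section{Introduction}

Fix an algebraically closed field $\bk$ of characteristic zero and an irreducible affine $\bk$-variety $X$, with coordinate ring $B$. The group $\Aut(X)$ is an ind-group \cite{FK}. We write $\Aut^\circ(X)$ for its identity component and $\SAut(X)$ for the subgroup generated by its $\G_a$-subgroups. Its maximal connected solvable subgroups are called \emph{Borel subgroups}.

The Borel subgroups of a connected linear algebraic group have two basic properties: they generate the group, and they are conjugate. Both properties hold for $\Aut(\Aff^2)$, by \cite{Jung,vdK} and \cite{BEE,CKRS}. They also hold when all nontrivial $\G_a$-actions on $X$ have the same invariants, because $\Aut^\circ(X)$ is then solvable by a theorem of Perepechko \cite{Per}.

For general $X$, the structure of an individual Borel subgroup is now known. It is the semidirect product of a torus and a nested unipotent group, its \emph{unipotent radical} \cite{CKRS}. Chitayat, Daigle and Regeta \cite{CDR} showed that it is determined by this radical, and so by finitely many commuting locally nilpotent derivations. This article asks whether the two properties above hold for such $X$.

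\bigskip
\noindent{\bf Generation by Borel subgroups.}
Consider the condition
\begin{equation}\tag{$*$}\label{star}
\text{some Borel subgroup of $\Aut(X)$ has a non-commutative unipotent radical.}
\end{equation}
It holds if and only if $X$ has a principal open subset of the form $Z\times\Aff^2$ (see \ref{borel}). Examples are the varieties $\SL_n$ $(n\ge2)$, products of two varieties with nontrivial $\G_a$-actions, affine varieties on which a simple algebraic group of rank at least $2$ acts nontrivially, and affine toric varieties whose cone has a regular $2$-dimensional face.

\begin{theoremA}
Suppose that $X$ satisfies \eqref{star} and that $\dim X\ge3$.
\begin{enumerate}[\rm(a)]
\item There exist a free group $F$ of rank $|\bk|$ and a homomorphism $\Psi:\Aut(X)\to F$ such that $\Psi(\Aut^\circ(X))=F$ and such that $\ker\Psi$ contains all Borel subgroups and all algebraic subgroups of $\Aut(X)$.
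\item If $\bk$ is uncountable, then a subgroup of $\Aut(X)$ generated by fewer than $|\bk|$ Borel subgroups and algebraic subgroups never contains $\SAut(X)$.
\end{enumerate}
\end{theoremA}

In particular, every group of cardinality at most $|\bk|$ is a quotient of $\Aut^\circ(X)$. The variety $X$ need not be smooth, normal, rational or flexible, and no description of any group of ``tame'' automorphisms of $X$ is used.

The closest earlier result is due to Blanc and Dubouloz \cite{BD}. They constructed particular surfaces $S$ for which the subgroup $\Aut(S)_{\rm alg}$ generated by all algebraic subgroups is not generated by countably many of them, and for which $\Aut(S)/\Aut(S)_{\rm alg}$ contains a free group of uncountable rank. Theorem A shows that, from dimension $3$ on, this behaviour is forced by \eqref{star}. Wild automorphisms were found on $\Aff^3$ by Shestakov and Umirbaev \cite{SU}, on the $3$-dimensional quadric cone by Arzhantsev and Gaifullin \cite{AG}, and on $\SL_2$ by Lamy and V\'en\'ereau \cite{LV}. In each case the tame group is generated by algebraic subgroups, so it lies in $\ker\Psi$. For $X=\Aff^n$, $\ker\Psi$ contains all tame and all exponential automorphisms.

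\bigskip
\noindent{\bf Conjugacy of Borel subgroups.}
Here a weaker hypothesis suffices. Let $\klnd(B)$ be the set of kernels of nonzero locally nilpotent derivations of $B$.

\begin{theoremB}
If there exist distinct $A,A'\in\klnd(B)$ with $A\cap A'\ne\bk$, then $\Aut(X)$ has exactly $|\bk|$ conjugacy classes of Borel subgroups.
\end{theoremB}

Non-conjugate Borel subgroups of $\Aut(\Aff^n)$, $n\ge3$, appear in \cite{RUS} and \cite{CKRS}. Continuous families of inequivalent $\Aff^1$-fibrations on certain surfaces appear in \cite{FKZ} and \cite{BD}. Theorems A and B characterize the plane.

\begin{corollaryC}
If $X$ satisfies \eqref{star}, then the following are equivalent:
\begin{enumerate}[\rm(i)]
\item $\Aut^\circ(X)$ is generated by the Borel subgroups of $\Aut(X)$;
\item all Borel subgroups of $\Aut(X)$ are conjugate;
\item $X\cong\Aff^2$.
\end{enumerate}
\end{corollaryC}

Combined with \cite{Per}, they give two further complete answers. Recall that $\ML(X)$ is the ring of functions invariant under all $\G_a$-actions, and that $X$ is \emph{rigid} if it has no nontrivial $\G_a$-action.

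\begin{corollaryD}
\mbox{}
\begin{enumerate}[\rm(a)]
\item If $\ML(X)\ne\bk$, then either $\Aut^\circ(X)$ is solvable or $\Aut(X)$ has $|\bk|$ conjugacy classes of Borel subgroups.
\item Let $X=Y\times\Aff^1$, with $Y$ affine and $\dim Y\ge2$. Then each of the conditions {\rm(i)} and {\rm(ii)} of Corollary~C is equivalent to the rigidity of $Y$.
\end{enumerate}
\end{corollaryD}

We do not settle the conjugacy question when $\klnd(B)$ has several elements and any two of them meet in $\bk$. Nor do we settle the generation question for all varieties that fail \eqref{star}.

\medskip
Here is the idea of the proof of Theorem A. Condition \eqref{star} gives a fibration of $X$ whose generic fibre is a plane, and this plane has its Jung--van der Kulk tree. The group $\Aut(X)$ need not preserve the fibration, so it need not act on the tree. However, each edge of the tree cuts in two the semigroup $\Vscr$ of finite-dimensional generating subspaces of $B$, and $\Aut(X)$ does act on $\Vscr$. We choose edges given by coordinates that degenerate strongly along a divisor of $X$. Proposition \ref{key} implies that the translates of the corresponding cuts never cross. The word $\Psi(g)$ then records the cuts that separate a base point $V_0$ from $gV_0$.

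Proposition \ref{key} is in the tradition of the Shestakov--Umirbaev inequality \cite{SU} and of Kuroda's version with differential forms \cite{Kur}, though its proof is different. It plays the role that Behrstock's inequality \cite{Beh} plays for mapping class groups. The use of non-crossing cuts goes back to Stallings and Dunwoody \cite{Dun}. The proof of Theorem B, based on Section \ref{secKernels}, is independent of this construction.

\section{Preliminaries}

\begin{noname}
Throughout, $n=\dim X$ and $L=\Frac B$. We identify $\Aut(X)$ with $\Aut_\bk(B)$ by $g\mapsto(g^*)^{-1}$. We write $\lnd(B)$ for the set of locally nilpotent derivations of $B$, and refer to \cite{Fre} for their basic properties.

Let $0\ne E\in\lnd(B)$ and $A=\ker E$. The ring $A$ is algebraically closed in $B$, and $B_b=A_b[s]$ for some $b\in A\setminus\{0\}$ and some $s$ with $E(s)=1$. The degree in $s$ extends to a function $\deg_E$ on $L$, which is nonnegative on $B\setminus\{0\}$. For a nonzero finite-dimensional subspace $V\subseteq B$ we put $\deg_EV=\max_{f\in V}\deg_Ef$.
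\end{noname}

\begin{noname}\label{borel}
A sequence $(D_1,\dots,D_m)$ in $\lnd(B)$ is \emph{admissible} if its terms commute and are linearly independent over $B$. In \cite{CDR}, following Perepechko, a Lie algebra of locally nilpotent derivations is attached to each admissible sequence; the set of these algebras is denoted $\DJL(B)$. We use the following facts from \cite[Corollary B and Theorem D]{CKRS} and \cite[Theorem D and Section 4]{CDR}.
\begin{enumerate}[\rm(a)]
\item Each Borel subgroup is \emph{nested}, that is, a countable increasing union of algebraic subgroups.
\item Taking the Lie algebra of the unipotent radical is a bijection from the Borel subgroups to the maximal elements of $\DJL(B)$, and it preserves conjugacy.
\item The algebra attached to $(D_1,\dots,D_m)$, $m\ge1$, has derived length $m$ and determines the ring $\ker D_m$. It is contained in a maximal element of $\DJL(B)$ that determines the same ring.
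\end{enumerate}
By (b) and (c), condition \eqref{star} holds if and only if there is an admissible sequence $(D_1,D_2)$.

Given such a sequence, let $R=\ker D_1\cap\ker D_2$. After multiplying $D_1$ and $D_2$ by nonzero elements of $R$, we can find $x,y\in B$ and $r\in R\setminus\{0\}$ such that
\begin{equation}\label{slices}
B_r=R_r[x,y],\qquad D_1=r\partial_x,\qquad D_2=r\partial_y,
\end{equation}
where $x,y$ are algebraically independent over $R$ \cite[Section 4]{CDR}. Conversely, if $B_r$ is a polynomial ring in $x,y$ over a subring, then $(r^N\partial_x,r^N\partial_y)$ is admissible for large $N$.
\end{noname}

\begin{noname}\label{valuations}
A valuation $\nu$ of $L/\bk$ with value group $\mathbb Z$ is \emph{divisorial} if its residue field has transcendence degree $n-1$. It is then the order along a prime divisor on a smooth model of $L$ \cite[Lemma 2.45]{KM}. By Abhyankar's inequality, its restriction to an intermediate field of $L/\bk$ is either trivial or a multiple of a divisorial valuation.

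For a nonzero rational $n$-form $\omega$, let $\lambda_\nu(\omega)$ be $1$ plus the order of $\omega$ along that divisor. Thus $\lambda_\nu(f\omega)=\nu(f)+\lambda_\nu(\omega)$.

If $0\neq E\in\lnd(B)$, then $\nu=-\deg_E$ is divisorial, and
\begin{equation}\label{negative}
\lambda_\nu(db_1\wedge\dots\wedge db_n)<0\quad\text{for all algebraically independent $b_1,\dots,b_n\in B$.}
\end{equation}
Indeed, this form equals $J\,ds\wedge\eta$, where $\eta$ is an $(n-1)$-form of the field $\Frac(\ker E)$ and $J$ is a polynomial in $s$ over that field. The form $ds\wedge\eta$ has a double pole at $s=\infty$.
\end{noname}

\begin{noname}\label{adjunction}
Let $Y$ be a smooth variety with a nowhere vanishing volume form $\omega$. Let $f_i$ be nonzero regular functions and $c_i\in\mathbb Q_{\ge0}$. The pair $(Y,\sum c_i\Div f_i)$ is \emph{log canonical} if $\lambda_\nu(\omega)\ge\sum c_i\nu(f_i)$ for all divisorial valuations $\nu$ that have a centre on $Y$. A reduced divisor with simple normal crossings gives a log canonical pair.

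We need the following case of inversion of adjunction \cite[Theorem 5.50]{KM}. \emph{Let $S\subset Y$ be a smooth prime divisor and $\Delta$ an effective $\mathbb Q$-divisor whose support does not contain $S$. If $(S,\Delta|_S)$ is log canonical, then $(Y,S+\Delta)$ is log canonical in a neighbourhood of $S$.}
\end{noname}

\section{Generating subspaces and the tree of a plane}\label{secTree}

\begin{notation}
Let $\Vscr$ be the set of finite-dimensional $\bk$-subspaces of $B$ that contain $1$ and generate $B$ as a $\bk$-algebra. The product $VV'$ of two subspaces is the span of the products of their elements, and $V^0=\bk$. For $f\in B$, put $[f]=\bk+\bk f$. If $V,V'\in\Vscr$, then $VV'$ and $V[f]$ belong to $\Vscr$.

In this section, $K$ is a field such that $\bk\subseteq K\subseteq L$, $K=\Frac(K\cap B)$, and the ring $KB$ is a polynomial ring in two variables over $K$.
\end{notation}

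\begin{noname}
For each pair $(u,v)$ with $KB=K[u,v]$, call $K+Kv$ a \emph{variable} and $K+Ku+Kv$ a \emph{frame}. Join these two spaces by an edge, denoted $e(u,v)$. This defines a bipartite graph $\Tscr_K$.

The stabilizers in $\Aut_K(KB)$ of the two ends of an edge are the triangular group and the affine group. By the theorem of Jung and van der Kulk \cite{Jung,vdK}, $\Aut_K(KB)$ is their amalgamated product over their intersection. So $\Tscr_K$ is a tree \cite[I.4.1]{Ser}.

Let $e=e(u,v)$. Order the monomials $u^iv^j$ first by $i+j$ and then by $i$. If $f\in KB\setminus\{0\}$ has leading monomial $u^av^b$, put
$$
d_e(f)=a+b\qquad\text{and}\qquad\sigma_e(f)=a-b .
$$
These numbers depend only on $e$ and $f$. For $V\in\Vscr$, define $d_e(V)$ and $\sigma_e(V)$ from the largest leading monomial of an element of $V$. This monomial is attained by a general element of $V$. We have $|\sigma_e(V)|\le d_e(V)$ and $d_e(V)\ge1$. Like $\deg_E$, the functions $d_e$ and $\sigma_e$ take products to sums.
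\end{noname}

\begin{lemma}\label{adjacent}
Let $V\in\Vscr$ and let $e\ne e'$ be edges of $\Tscr_K$ with a common vertex.
\begin{enumerate}[\rm(a)]
\item If the common vertex is a frame, then $\sigma_e(V)+\sigma_{e'}(V)\ge0$.
\item If the common vertex is a variable, then $\sigma_e(V)+\sigma_{e'}(V)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may replace $V$ by a general element $f\in V$. Note that $f\notin K$.

(a) Let $d=d_e(f)=d_{e'}(f)$. Then $\sigma_e(f)=d-2b$ and $\sigma_{e'}(f)=d-2b'$, where $b$ and $b'$ are the multiplicities of two non-proportional linear forms in the degree $d$ part of $f$. So $b+b'\le d$.

(b) We can write $e=e(u,v)$ and $e'=e(u-q(v),v)$ with $\deg q\ge2$. Factor $f=p(v)\prod_i(u-\phi_i)$ over an algebraic closure of $K((1/v))$, to which the degree in $v$ extends. Allowing rational exponents of $v$, we can compute $\sigma_e$ and $\sigma_{e'}$ factor by factor.

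The factor $u-\phi$ contributes $1$ to $\sigma_e(f)$ if $\deg\phi\le1$, and it contributes $-\deg\phi<-1$ otherwise. Its contribution to $\sigma_{e'}(f)$ is given by the same rule applied to $\phi-q$. At most one of $\phi$ and $\phi-q$ has degree $\le1$, so the two contributions have a negative sum. The factor $p(v)$ contributes $-2\deg p\le0$ in total, and $\deg p>0$ if there is no other factor.
\end{proof}

\begin{definition}
The two \emph{sides} of an edge $e$ are $H_e=\{V\in\Vscr\mid\sigma_e(V)<0\}$ and $\Vscr\setminus H_e$. We say that $e$ \emph{separates} $V$ and $V'$ if they lie on different sides of $e$. In that case,
\begin{equation}\label{between}
\sigma_e(V^iV'^j)=0,\qquad\text{where }(i,j)=\big(|\sigma_e(V')|,|\sigma_e(V)|\big)\ne(0,0).
\end{equation}
\end{definition}

\begin{lemma}\label{sink}
There is a surjective map $o$ from $\Vscr$ to the vertices of $\Tscr_K$ with the following property: $V\in H_e$ if and only if $o(V)$ is closer to the variable of $e$ than to its frame. In particular, the edges that separate $V$ and $V'$ are those on the path from $o(V)$ to $o(V')$.
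\end{lemma}

\begin{proof}
Given $V$, orient each edge $e$ towards its variable if $\sigma_e(V)<0$, and towards its frame otherwise. By Lemma \ref{adjacent}, at most one edge leaves any vertex. By the same lemma, the integers $|\sigma_e(V)|$ do not increase along a directed path, and they decrease strictly at each variable. So there is a vertex $o(V)$ that no edge leaves. By induction on the distance, every edge points towards $o(V)$.

For surjectivity, fix $V\in\Vscr$. Given a frame $K+Ku+Kv$, let $f\in B$ be a nonzero $K$-multiple of $uv(u+v)$. For all edges $e$ at this frame we have $\sigma_e(f)\ge1$ and $\sigma_e(V)\ge-d_e(V)$, and $d_e(V)$ does not depend on $e$. So the frame is $o(V[f]^N)$ for large $N$.

Given a variable $K+Kv$, let $f\in B$ be a nonzero $K$-multiple of $v$. All edges $e$ at this vertex have $\sigma_e(f)=-1$, and at most one has $\sigma_e(V)\ge0$. So the variable is $o(V[f]^N)$ for large $N$.
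\end{proof}

\section{A degree inequality}\label{secInequality}

\begin{proposition}\label{vertex}
Suppose that $L=K(u,v)$, where $K/\bk$ has a transcendence basis $t_1,\dots,t_{n-2}$. Let $f\in K[u,v]$ have leading term $\ell\,u^av^a$, with $\ell\in K^*$ and $a\ge1$, for the order of Section \ref{secTree}. If $\nu$ is a divisorial valuation of $L$ that is nontrivial on $K$, then
$$
\lambda_\nu\Big(\frac{dt_1}{t_1}\wedge\dots\wedge\frac{dt_{n-2}}{t_{n-2}}\wedge du\wedge dv\Big)\ \ge\ \frac{\nu(f/\ell)}{a}.
$$
\end{proposition}

\begin{proof}
By \ref{valuations}, there are a smooth affine model $Y$ of $K$ and a smooth prime divisor $S=\Div\varpi$ on $Y$ whose local ring is the valuation ring of $\nu|_K$. We may shrink $Y$ around the generic point of $S$, and so assume that it has a nowhere vanishing volume form $\omega$.

Choose positive integers $p>q$ with $p/q$ close to $1$. Every monomial $u^iv^j\ne u^av^a$ of $f$ then satisfies $pi+qj<(p+q)a$. Put
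$$
u_1=\varpi^pu,\qquad v_1=\varpi^qv,\qquad f_1=\varpi^{(p+q)a}f/\ell .
$$
After replacing $(p,q)$ by a large multiple and shrinking $Y$, we have $\nu(u_1)>0$, $\nu(v_1)>0$ and
$$
f_1\in u_1^av_1^a+\varpi\,\bk[Y][u_1,v_1].
$$
Regard $u_1,v_1$ as coordinates on the second factor of $Y\times\Aff^2$. Then $\nu$ has a centre on $Y\times\Aff^2$, contained in $S\times\Aff^2$. The restriction of $\frac1a\Div f_1$ to $S\times\Aff^2$ is the reduced normal crossing divisor $\Div(u_1v_1)$. So \ref{adjunction} gives
$$
\lambda_\nu(\omega\wedge du_1\wedge dv_1)\ge\nu(\varpi)+\nu(f_1)/a .
$$
Since $\omega\wedge du_1\wedge dv_1=\varpi^{p+q}\,\omega\wedge du\wedge dv$, the terms in $p+q$ cancel and we obtain
$$
\lambda_\nu(\varpi^{-1}\omega\wedge du\wedge dv)\ge\nu(f/\ell)/a .
$$
Finally, $\bigwedge_i dt_i/t_i$ has at most a simple pole along $S$. It is therefore the product of $\varpi^{-1}\omega$ and an element of $K$ on which $\nu$ is nonnegative.
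\end{proof}

\begin{notation}\label{setup}
Until the end of Section \ref{secWalls}, assume that $X$ satisfies \eqref{star} and that $n\ge3$. Fix $D_1,D_2,R,x,y,r$ as in \eqref{slices} and put $K=\Frac R$. Then $KB=K[x,y]$ and $K\cap B=R$. The ring $R_r$ is finitely generated. Multiplying $r,D_1,D_2$ by an element of $R$, we may assume that it is regular.

Choose a transcendence basis $t_1,\dots,t_{n-2}\in R$ of $K$. Replacing $t_1$ by $t_1+1$ if necessary, we may assume that $rt_1\cdots t_{n-2}$ is nonconstant. Rescaling $t_1$, we may assume that it takes the value $1$ on $X$. Put
$$
\pi=1-rt_1\cdots t_{n-2}\qquad\text{and}\qquad h=\pi^6 .
$$
Then $\pi$ is a nonzero nonunit of $B$. Since $r$ and $h$ are comaximal, $B_r\cap B_h=B$. If $E\in\lnd(B)$ and $E(K)\ne0$, then $E(t_i)\ne0$ for some $i$, and so
\begin{equation}\label{degpi}
\textstyle\deg_E\pi=\deg_Er+\sum_i\deg_Et_i\ \ge\ 1 .
\end{equation}
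For $Q\in R[T]$ and $c\in\bk$, define
$$
z_Q=hx+rQ(y),\qquad e_Q=e(z_Q,y),\qquad P_c=T^6+T^4+T^3+cT^2 .
$$
In particular $e_0=e(x,y)$. In the coordinates $(z,y)=(z_Q,y)$, the derivations
\begin{equation}\label{partials}
D_1=rh\,\partial/\partial z\qquad\text{and}\qquad\Delta_Q:=hD_2-rQ'(y)D_1=rh\,\partial/\partial y
\end{equation}
belong to $\lnd(B)$, and their common kernel is $R$.
\end{notation}

\begin{proposition}\label{key}
Let $c\in\bk$ and $e=e_{P_c}$. If $V\in\Vscr$ satisfies $\sigma_e(V)=0$, then
$$
\deg_EV\ge\tfrac32\,d_e(V)\qquad\text{for every $E\in\lnd(B)$ with $E(K)\ne0$.}
$$
\end{proposition}

\begin{proof}
Write $P=P_c$ and $z=z_P$. Choose $f\in V$ with leading term $\ell z^ay^a$, where $2a=d_e(V)$.

We first bound the denominator of $\ell$. The element $y$ is a root of the monic polynomial $P(T)-(z-hx)/r$ over $R_r[x,z]$. So the products $y^iz^jx^l$ with $0\le i<6$ span $B_r$ over $R_r$. As $x=(z-rP(y))/h$, such a product has leading term $(-r/h)^lz^jy^{i+6l}$. These leading monomials are distinct, so
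$$
h^{\lfloor a/6\rfloor}\ell\in R_r .
$$
Since $f$ has degree $2a$ in $(z,y)$, \eqref{partials} also gives $(a!)^2(rh)^{2a}\ell=D_1^a\Delta_P^a(f)\in B$. Hence $r^{2a}h^{\lfloor a/6\rfloor}\ell\in B_r\cap B_h=B$, and therefore
\begin{equation}\label{degl}
\deg_E\ell\ge-2a\deg_Er-a\deg_E\pi .
\end{equation}

Now apply Proposition \ref{vertex} with $\nu=-\deg_E$ and $(u,v)=(z,y)$. The form that appears there is
$$
\frac{h}{t_1\cdots t_{n-2}}\;dt_1\wedge\dots\wedge dt_{n-2}\wedge dx\wedge dy .
$$
By \eqref{negative}, its $\lambda_\nu$ is at most $\sum_i\deg_Et_i-6\deg_E\pi$. Using \eqref{degl} and then \eqref{degpi}, we get
\begin{align*}
\deg_Ef&\ge\textstyle\deg_E\ell+a\big(6\deg_E\pi-\sum_i\deg_Et_i\big)\\
&\ge\textstyle a\big(5\deg_E\pi-2\deg_Er-\sum_i\deg_Et_i\big)\ \ge\ 3a\deg_E\pi\ \ge\ 3a .\qedhere
\end{align*}
\end{proof}

\section{Walls}\label{secWalls}

We keep Notation \ref{setup}. For $Q\in R[T]$, let $\tau_Q=\exp(h^{-1}Q(y)D_1)$. This automorphism of $B_h$ fixes $R$ and $y$, and sends $hx$ to $z_Q$. So $\tau_Q(e_0)=e_Q$.

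We begin with the automorphisms that will map to a basis of the free group. They are obtained by inverting a polynomial modulo $h$, a device that goes back to Russell \cite{Rus}.

\begin{lemma}\label{gc}
For each $c\in\bk$ there exist $Q_c\in R[T]$ and $g_c\in\Aut^\circ(X)$ such that $g_c$ fixes $R$ pointwise and
$$
g_c(y)=y+\pi rz_{P_c},\qquad g_c(z_{Q_c})=z_{P_c},\qquad Q_c\equiv P_c-\pi r^2P_cP_c'\pmod{\pi^2}.
$$
\end{lemma}

\begin{proof}
Write $P=P_c$, let $s$ be an indeterminate, and put $\phi(T)=T+s\pi r^2P(T)$. Since $\pi$ is nilpotent modulo $h$, the substitution $T\mapsto\phi(T)$ is an automorphism of $(R/hR)[s][T]$. So there is $Q\in R[s][T]$ with $Q(\phi(T))\equiv P(T)\pmod h$, and we can choose it to equal $P$ at $s=0$. Modulo $h$, the inverse substitution is $T\mapsto T-s\pi r^2Q(T)$. Therefore
\begin{equation}\label{inverse}
P\big(T-s\pi r^2Q(T)\big)\equiv Q(T)\pmod h .
\end{equation}
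In particular, $Q\equiv P-s\pi r^2PP'\pmod{\pi^2}$.

Consider the $R[s]$-automorphism $g=\tau_P\circ\exp(s\pi hxD_2)\circ\tau_Q^{-1}$ of $B_h[s]$. It satisfies $g(z_Q)=z_P$ and
\begin{align*}
g(y)&=y+s\pi rz_P, & h\,g(x)&=z_P-rQ(g(y)),\\
g^{-1}(y)&=y-s\pi rz_Q, & h\,g^{-1}(x)&=z_Q-rP(g^{-1}(y)).
\end{align*}
The two expressions on the right are divisible by $h$ in $R[s][x,y]$, by the choice of $Q$ and by \eqref{inverse}. So $g$ and $g^{-1}$ preserve $B_r[s]$, and hence also $B[s]=B_r[s]\cap B_h[s]$. Thus $g$ is a family of automorphisms of $X$ parametrized by $\Aff^1$, equal to the identity at $s=0$. Take $s=1$.
\end{proof}

\begin{lemma}\label{orbits}
There is a subset $I\subseteq\bk$ with finite complement that has the following property. Let $c\in I$, $c'\in\bk$ and $Q\in\{0,P_{c'},Q_{c'}\}$. If some $g\in\Aut(X)$ satisfies $g(K)=K$ and $g(e_{P_c})=e_Q$, then $Q=P_c$.
\end{lemma}

\begin{proof}
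Consider pairs $(\q,e)$, where $\q$ is a height one prime of $B$ and $e$ is an edge of $\Tscr_K$. Write $(\q,e)\sim(\q',e')$ if some $\bk$-automorphism $\theta$ of $L$ satisfies $\theta(K)=K$, $\theta(B_\q)=B_{\q'}$ and $\theta(e)=e'$. This is an equivalence relation.

If $r\notin\q$ and $\q\cap R\ne0$, then $\q B_r$ is extended from a height one prime of the regular ring $R_r$. In that case $O=B_\q\cap K$ is a discrete valuation ring, and $B_\q$ is the ring of its Gauss valuation on $K(x,y)$. Fix a height one prime $\q_0$ containing $\pi$; it is of this kind. We claim that, for $c\in\bk$ and $Q$ as in the statement,
\begin{equation}\label{local}
\text{if $(\q_0,e_{P_c})\sim(\q,e_Q)$ and $r\notin\q$, then $Q=P_c$.}
\end{equation}

Let $\theta$ realize the equivalence. As $\theta(\pi)\in K^*$ is a nonunit of $B_\q$, we have $\q\cap R\neq0$. Let $\mathfrak m$ be the maximal ideal of $O=B_\q\cap K$. There are $\alpha,\gamma\in K^*$ and $\beta,\eta,\zeta\in K$ such that $\theta(y)=\gamma y+\eta$ and $\theta(z_{P_c}/r)=\alpha z_Q/r+\beta y+\zeta$. The second equation reads
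$$
\theta(h/r)\,\theta(x)=\alpha(h/r)\,x+\alpha Q(y)+\beta y+\zeta-P_c(\gamma y+\eta).
$$
The elements $\theta(x),\theta(y)$ lie in $B_\q$, and their residues are algebraically independent over $O/\mathfrak m$. Hence $\gamma\in O^*$, $\eta\in O$ and $\theta(x)\in O^*x+O[y]$. It follows that $\alpha hO=\theta(h)O\subseteq\mathfrak m$ and that
\begin{equation}\label{congruence}
\text{the coefficients of $P_c(\gamma T+\eta)-\alpha Q(T)$ in degrees $\ge2$ belong to $\alpha hO$.}
\end{equation}

Let $q_6\in O$ be the coefficient of $T^6$ in $Q$. By \eqref{congruence}, $\alpha q_6\in O^*$. So $Q\ne0$ and $\alpha^{-1}\in O$, whence $h\in\mathfrak m$ and $\pi\in\mathfrak m$. As $q_6\equiv1\pmod\pi$, we get $\alpha\in O^*$.

The coefficient of $T^{11}$ in $Q_{c'}$ is congruent to $-6\pi r^2$ modulo $\pi^2$, so it is not in $hO$. Hence \eqref{congruence} forces $Q=P_{c'}$. Now reduce \eqref{congruence} modulo $\mathfrak m$. Degree $5$ gives $\eta\equiv0$. Degrees $4$ and $3$ give $\gamma^4\equiv\gamma^3\equiv\alpha$, so $\gamma\equiv\alpha\equiv1$. Degree $2$ gives $c=c'$. This proves \eqref{local}.

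By \eqref{local}, the pairs $(\q_0,e_{P_c})$, $c\in\bk$, are pairwise inequivalent. Only finitely many height one primes contain $r$. So the set $I$ of those $c$ for which $(\q_0,e_{P_c})$ is equivalent to no pair $(\q',e_0)$ with $r\in\q'$ has finite complement.

Let $c\in I$ and $g$ be as in the statement, and put $\q=g(\q_0)$. Then $(\q_0,e_{P_c})\sim(\q,e_Q)$. If $r\in\q$, then $h\notin\q$, and $\tau_Q^{-1}$ shows that $(\q,e_Q)\sim(\q',e_0)$ for some $\q'$ containing $r$. This contradicts $c\in I$. So $r\notin\q$, and \eqref{local} applies.
\end{proof}

\begin{definition}\label{walls}
Let $c\in I$. A \emph{wall of type $c$} is a pair $w=(g(K),g(e_{P_c}))$ with $g\in\Aut(X)$. We put $K_w=g(K)$ and regard $w$ as an edge of $\Tscr_{K_w}$, so that $d_w$, $\sigma_w$ and $H_w$ are defined.

By Lemma \ref{orbits}, each wall has exactly one type, and the edges $e_0$ and $e_{Q_c}$ are not walls. The group $\Aut(X)$ permutes the walls, preserves their types, and satisfies $gH_w=H_{gw}$. Transporting \eqref{partials} and Proposition \ref{key} by $g$ gives the following facts for every wall $w$.
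\begin{enumerate}[\rm(a)]
\item If $K'\ne K_w$ is the image of $K$ under an element of $\Aut(X)$, then there is $E\in\lnd(B)$ such that $E(K')\ne0$ and $\deg_EV\le d_w(V)$ for all $V\in\Vscr$.
\item If $\sigma_w(V)=0$, $E\in\lnd(B)$ and $E(K_w)\ne0$, then $\deg_EV\ge\frac32d_w(V)$.
\end{enumerate}
For (a), note that $K'$ and $K_w$ are algebraically closed in $L$ and have the same transcendence degree. So $K'\not\subseteq K_w$, and one of $gD_1g^{-1}$ and $g\Delta_{P_c}g^{-1}$ is nonzero on $K'$. For the same reason, if $K_w\ne K$, then one of $D_1,D_2$ is nonzero on $K_w$.
\end{definition}

\begin{proposition}\label{nested}
Let $w\ne w'$ be walls.
\begin{enumerate}[\rm(a)]
\item If $K_w\ne K_{w'}$, then no $V\in\Vscr$ satisfies $\sigma_w(V)=\sigma_{w'}(V)=0$.
\item Some side of $w$ is disjoint from some side of $w'$.
\item No side of $w$ is a side of $w'$.
\end{enumerate}
\end{proposition}

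\begin{proof}
(a) For such a $V$, facts (a) and (b) of \ref{walls} give $d_w(V)\ge\frac32d_{w'}(V)$ and $d_{w'}(V)\ge\frac32d_w(V)$. This is impossible, since $d_w(V)\ge1$.

If $K_w=K_{w'}$, then (b) and (c) follow from Lemma \ref{sink}, because they hold for the partitions of the vertices of a tree defined by two distinct edges. So assume that $K_w\ne K_{w'}$.

(b) Suppose that all four intersections of sides are nonempty. Each side of $w'$ is closed under products. By \eqref{between} for $w$, each side of $w'$ then contains an element on which $\sigma_w$ vanishes. Applying \eqref{between} for $w'$ to these two elements contradicts (a).

(c) By Lemma \ref{sink} there are $V_1,V_2\in\Vscr$ separated by $w$, and so by \eqref{between} there is $V$ with $\sigma_w(V)=0$. By (a), $\sigma_{w'}(V)\ne0$. For large $N$, the spaces $V^NV_1$ and $V^NV_2$ are separated by $w$ but not by $w'$.
\end{proof}

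\begin{proposition}\label{finite}
Any $V,V'\in\Vscr$ are separated by only finitely many walls.
\end{proposition}

\begin{proof}
By Lemma \ref{sink}, it is enough to show that the separating walls $w$ involve only finitely many fields $K_w$. Choose $N$ such that $V\subseteq V'^N$ and $V'\subseteq V^N$, and such that $V$ and $V'$ have degree at most $N$ for both $D_1$ and $D_2$.

Let $w$ separate $V$ and $V'$, with $K_w\ne K$, and let $(i,j)$ be given by \eqref{between}. Fact (b) of \ref{walls}, applied to $V^iV'^j$ and to one of $D_1,D_2$, gives
$$
(i+j)N\ge i\,d_w(V)+j\,d_w(V').
$$
So one of $d_w(V),d_w(V')$ is at most $N$. Then both are at most $N^2$, and hence $i,j\le N^2$. By Proposition \ref{nested}(a), each pair $(i,j)$ arises from at most one field $K_w$.
\end{proof}

\begin{lemma}\label{base}
Let $o_0$ be the frame $K+Kx+Ky$. There is $V_0\in\Vscr$ with the following property. If $g\in\Aut(X)$ fixes $R$ pointwise, then the walls that separate $V_0$ and $gV_0$ are exactly the walls on the path from $o_0$ to $g(o_0)$ in $\Tscr_K$.
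\end{lemma}

\begin{proof}
Call $V\in\Vscr$ \emph{adapted} if $\deg_EV\ge\max_i\deg_{D_i}V$ for all $E\in\lnd(B)$ with $E(K)\ne0$. Products of adapted spaces are adapted. By \eqref{degpi}, $V[\pi]^N$ is adapted for any $V\in\Vscr$ and all large $N$. It is adapted for all $N\ge0$ if $V$ is.

If $V$ is adapted and $K_w\ne K$, then $\sigma_w(V)\ne0$. Otherwise, facts (a) and (b) of \ref{walls} would give an $E$ such that
$$
d_w(V)\ge\deg_EV\ge\max_i\deg_{D_i}V\ge\tfrac32d_w(V).
$$
By \eqref{between}, it follows that two adapted spaces are separated only by walls with $K_w=K$.

Multiplication by $[\pi]$ does not change the vertex $o(V)$ of $\Tscr_K$. So Lemma \ref{sink} gives an adapted $V_0$ with $o(V_0)=o_0$, and no wall separates $V_0$ from $V_N=V_0[\pi]^N$. Hence no wall separates $gV_0$ from $gV_N=(gV_0)[\pi]^N$. For large $N$ the space $gV_N$ is adapted, and $o(gV_N)=g(o_0)$. Now apply Lemma \ref{sink} to $V_0$ and $gV_N$.
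\end{proof}

\section{Conjugacy classes of kernels}\label{secKernels}

In this section $X$ is again arbitrary. We attach to each kernel a finite set of curves, and then we make these curves vary.

\begin{definition}
Let $C\in\klnd(B)$, and let $\q$ be a height one prime of $B$ with $\q\cap C\ne0$. Put $\kappa(\q)=\Frac(B/\q)$ and $\kappa_C(\q)=\Frac(C/\q\cap C)$. The algebraic closure of $\kappa_C(\q)$ in $\kappa(\q)$ is a finite extension of $\kappa_C(\q)$; let $N_C(\q)$ be its Galois closure. Call $\q$ \emph{special for $C$} if $N_C(\q)\ne\kappa_C(\q)$.

Let $\Gamma(C)$ be the set of isomorphism classes of smooth projective curves of genus at least $2$ whose function field embeds over $\bk$ in $N_C(\q)$ for some special $\q$. This set depends only on the $\Aut(X)$-orbit of $C$.
\end{definition}

\begin{lemma}\label{severi}
The set $\Gamma(C)$ is finite.
\end{lemma}

\begin{proof}
Write $B_b=C_b[s]$. If $b\notin\q$, then $\q B_b=(\q\cap C)B_b$, so $\kappa(\q)=\kappa_C(\q)(s)$ and $\q$ is not special. Hence there are finitely many special primes.

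Let $Y$ be a smooth projective model of $N_C(\q)$, of positive dimension. Every rational map from $Y$ to a curve of positive genus is a morphism. If it is nonconstant, it remains so on a fixed smooth complete intersection curve in $Y$. By the theorem of de Franchis and Severi \cite{Sam}, a fixed curve dominates only finitely many curves of genus at least $2$, up to isomorphism.
\end{proof}

\begin{proposition}\label{kernels}
If there exist distinct $A,A'\in\klnd(B)$ with $A\cap A'\ne\bk$, then $\klnd(B)$ has at least $|\bk|$ orbits under $\Aut(X)$.
\end{proposition}

\begin{proof}
Write $A=\ker D$ and $A'=\ker E$, and choose $t\in(A\cap A')\setminus\bk$. For $a\in B\setminus\{0\}$ with $\deg_Da=j$, put $\hat a=D^j(a)/j!\in A$.

\emph{Step 1: choice of a divisor.} Since $A'\not\subseteq A$, the valuation $-\deg_D$ is nontrivial on $\Frac A'$. By \ref{valuations}, the residue field of its restriction has transcendence degree $n-2$. The nonzero elements of this field are the quotients $\hat a/\hat a'$, where $a,a'\in A'$ have the same degree. The field contains $t$, so $n\ge3$.

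Extend $t$ to a transcendence basis of this field, and choose a common denominator of positive degree. We obtain $a_0,\dots,a_{n-3}\in A'$, all of the same degree $j\ge1$, such that $t$ and the elements $p_i=\hat a_i/\hat a_0$ $(1\le i\le n-3)$ are algebraically independent. Then $t,a_0,\dots,a_{n-3}$ are algebraically independent, so
$$
d=[\Frac A':\bk(t,a_0,\dots,a_{n-3})]
$$
is finite.

As $A$ has transcendence degree $n-1$, there is $f_0\in A$ such that $\rho=\hat a_0f_0^j$ is transcendental over $\bk(t,p_1,\dots,p_{n-3})$. Take a smooth point of $X$ at which the map $(t,p_1,\dots,p_{n-3},\rho)$ to $\Aff^{n-1}$ is defined and smooth. Subtract a constant from $t$ so that $t$ vanishes there, and let $\q$ be the ideal of the component of $\{t=0\}$ through that point. Then $B_\q$ is a discrete valuation ring with uniformizer $t$. The residues $\bar p_1,\dots,\bar p_{n-3},\bar\rho$ are algebraically independent over $\bk$.

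\emph{Step 2: a family of kernels.} Fix a multiple $m\ge5$ of $d!$. For a monic $\phi\in\bk[T]$ of degree $m$, put
$$
\Phi=T\phi^j,\qquad\theta=\exp\big(t^{-1}f_0\,\phi(\rho)D\big)\in\Aut_\bk(B_t),\qquad C=B\cap\theta(A'_t).
$$
For large $N$, the derivation $t^N\theta E\theta^{-1}$ restricts to a locally nilpotent derivation of $B$ with kernel $C$. So $C\in\klnd(B)$.

The ring $C$ contains $t$ and the elements $b_i=t^j\theta(a_i)$. Their residues modulo $\q$ are $\bar b_0=\Phi(\bar\rho)$ and $\bar b_i=\bar p_i\Phi(\bar\rho)$ for $i\ge1$, and these are algebraically independent. So the valuation of $B_\q$, restricted to $\bk(t,b_0,\dots,b_{n-3})$, has residue field
$$
\kappa_0=\bk\big(\bar p_1,\dots,\bar p_{n-3},\Phi(\bar\rho)\big).
$$
Since $[\Frac C:\bk(t,b_0,\dots,b_{n-3})]\le d$, we have $[\kappa_C(\q):\kappa_0]\le d$.

The polynomial $\Phi(T)-\Phi(\bar\rho)$ is irreducible over $\kappa_0$, and its degree $1+jm$ is prime to $d!$. It therefore remains irreducible over $\kappa_C(\q)$. It has the root $\bar\rho$ in $\kappa(\q)$, so $\q$ is special for $C$ and the polynomial splits in $N_C(\q)$. Let $Y_\phi\to\Proj^1$ be the Galois closure of the cover $\Phi:\Proj^1\to\Proj^1$. We have shown that $Y_\phi\in\Gamma(C)$ whenever $Y_\phi$ has genus at least $2$.

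\emph{Step 3: counting.} The polynomials $\phi$ form an affine space $\Aff^m$. Only finitely many of them give a prescribed branch set. Indeed, there are finitely many covers with a given degree and branch set, and each is represented by finitely many monic polynomials that vanish at $0$.

Hence the $\phi$ that give at most four branch points lie in a proper closed subset of $\Aff^m$. For all other $\phi$, the curve $Y_\phi$ has genus at least $2$, by the Riemann--Hurwitz formula. Such a curve has a finite automorphism group, so it determines the branch set up to $\operatorname{PGL}_2(\bk)$ and finitely many choices. Thus the $\phi$ that give a prescribed curve of genus at least $2$ lie in a closed subset of dimension at most $3$.

Suppose that $\klnd(B)$ has fewer than $|\bk|$ orbits. By Lemma \ref{severi}, $\Aff^m$ is then a union of fewer than $|\bk|$ proper closed subsets, which is impossible.
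\end{proof}

\section{Borel subgroups of $\Aut(X)$}

\begin{noname}{\bf Proof of Theorem A.}
We use the walls of Section \ref{secWalls}. Let $F$ be the free group with basis $(\xi_c)_{c\in I}$. Its rank is $|\bk|$.

Let $V,V'\in\Vscr$. By Proposition \ref{finite}, finitely many walls separate them. Consider two of these walls. Their sides containing $V$ meet, and so do their sides containing $V'$. By Proposition \ref{nested}(b) and (c), one of the two sides containing $V$ is therefore strictly contained in the other. So we can number the separating walls $w_1,\dots,w_l$ in exactly one way such that their sides containing $V$ increase. Let $c_i$ be the type of $w_i$, and define
$$
\psi(V,V')=\xi_{c_1}^{\epsilon_1}\cdots\xi_{c_l}^{\epsilon_l},\qquad\text{where $\epsilon_i=1$ if $V\in H_{w_i}$ and $\epsilon_i=-1$ otherwise.}
$$
Clearly $\psi(gV,gV')=\psi(V,V')$ for all $g\in\Aut(X)$. We claim that
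\begin{equation}\label{cocycle}
\psi(V_1,V_2)\,\psi(V_2,V_3)=\psi(V_1,V_3)\qquad\text{for all $V_1,V_2,V_3\in\Vscr$.}
\end{equation}

A wall that separates two of the three spaces separates exactly one $V_i$ from the other two; say that it \emph{isolates} $V_i$. Let $\vartheta_i$ be the word formed as above from the walls that isolate $V_i$, with $V_i$ in the role of $V$. For $i\ne j$, the walls that separate $V_i$ and $V_j$ are those that isolate $V_i$ or $V_j$. The former come first, because their sides containing $V_i$ omit the third space, while those of the latter contain it. Hence $\psi(V_i,V_j)=\vartheta_i\vartheta_j^{-1}$, which proves \eqref{cocycle}.

(a) Take $V_0$ as in Lemma \ref{base}. By \eqref{cocycle}, $\Psi(g)=\psi(V_0,gV_0)$ defines a homomorphism $\Aut(X)\to F$.

Let $c\in I$ and let $g_c\in\Aut^\circ(X)$ be as in Lemma \ref{gc}. Consider the vertices
$$
o_0,\qquad K+Ky,\qquad K+Ky+Kz_{P_c},\qquad K+Kg_c(y),\qquad g_c(o_0)
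$$
of $\Tscr_K$. They are joined successively by the edges $e_0$, $e_{P_c}$, $g_c(e_{Q_c})$ and $g_c(e_0)$. Consecutive edges are distinct, so this is the path from $o_0$ to $g_c(o_0)$. By \ref{walls}, the only wall on it is $e_{P_c}$. Lemma \ref{base} now gives $\Psi(g_c)=\xi_c^{\pm1}$. Thus $\Psi(\Aut^\circ(X))=F$.

An algebraic subgroup $G$ of $\Aut(X)$ is linear, so $G^\circ$ is generated by copies of the divisible groups $\G_a$ and $\G_m$. A free group has no nontrivial divisible or finite subgroup, so $\Psi(G)=\{1\}$. By \ref{borel}(a), $\Psi$ is also trivial on every Borel subgroup.

(b) For $J\subseteq I$, let $G_J$ be the set of $g\in\Aut(X)$ such that every wall separating $V_0$ and $gV_0$ has its type in $J$. This is a subgroup of $\Aut(X)$.

Let $G$ be an algebraic subgroup. Its action on $B$ is locally finite, so it stabilizes some $V\in\Vscr$. For $g\in G$, a wall that separates $V_0$ and $gV_0$ separates either $V_0$ and $V$, or $gV$ and $gV_0$. Hence $G\subseteq G_J$, where $J$ is the finite set of types of the walls that separate $V_0$ and $V$. By \ref{borel}(a), each Borel subgroup lies in some $G_J$ with $J$ countable. As $\bk$ is uncountable, a group generated as in the statement lies in some $G_J$ with $J\ne I$.

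Choose $c\in I\setminus J$ and put $P=P_c$. The automorphism $g=\exp(z_P\Delta_P)$ belongs to $\SAut(X)$. It fixes $R$ and $z_P$, and sends $y$ to $y+rhz_P$. The path from $o_0$ to $g(o_0)$ therefore consists of the edges $e_0$, $e_P$, $g(e_P)$ and $g(e_0)$. By Lemma \ref{base}, $g\notin G_J$. \hfill\qedsymbol
\end{noname}

\begin{noname}{\bf Proof of Theorem B.}
By \ref{borel}(b) and (c), there is a surjection from the set of Borel subgroups onto $\klnd(B)$ that sends conjugate subgroups to kernels in the same orbit. So Proposition \ref{kernels} gives at least $|\bk|$ conjugacy classes. There are at most $|\bk|$ Borel subgroups, since each is determined by finitely many derivations of $B$. \hfill\qedsymbol
\end{noname}

\begin{noname}{\bf Proof of Corollary C.}
The plane satisfies (i) by \cite{Jung,vdK} and (ii) by \cite{BEE,CKRS}. Conversely, let $(D_1,D_2)$ be admissible. If $n=2$, then $R=\bk$ in \eqref{slices}, so $X\cong\Aff^2$. If $n\ge3$, then (i) fails by Theorem A, and (ii) fails by Theorem B applied to $\ker D_1$ and $\ker D_2$. \hfill\qedsymbol
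\end{noname}

\begin{noname}{\bf Proof of Corollary D.}
If $\klnd(B)$ has at most one element, then $\Aut^\circ(X)$ is the semidirect product of a torus and an abelian group \cite[Theorems 1.2 and 1.3]{Per}. It is then the only Borel subgroup. If $\klnd(B)$ has two elements, both contain $\ML(X)$. So (a) follows from Theorem B.

For (b), suppose first that $Y$ is rigid. Then $\bk[Y]$ is the only element of $\klnd(B)$ \cite{CML}, and (i) and (ii) hold by the previous paragraph. If $Y$ is not rigid, then $X$ satisfies \eqref{star} and has dimension at least $3$, so Corollary C applies. \hfill\qedsymbol
\end{noname}

\begin{example}
Let $X$ be the threefold $x_1x_4-x_2x_3=\epsilon$ in $\Aff^4$. This is $\SL_2$ for $\epsilon=1$ and the quadric cone for $\epsilon=0$. In Notation \ref{setup} we can take
$$
D_1=x_3\partial_{x_1}+x_4\partial_{x_2},\qquad D_2=x_3\partial_{x_4}+x_1\partial_{x_2},\qquad(x,y)=(x_1,x_4),\qquad r=t_1=x_3 .
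$$
The automorphism $g_c$ then fixes $x_3$ and sends $x_4$ to
$$
x_4+x_3(1-x_3^2)\Big((1-x_3^2)^6x_1+x_3\big(x_4^6+x_4^4+x_4^3+cx_4^2\big)\Big).
$$
After finitely many values of $c$ are removed, the $g_c$ freely generate a free subgroup of $\Aut^\circ(X)$. No nontrivial element of this subgroup is a product of elements of algebraic subgroups.
\end{example}

\end{document}
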